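\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Es}{\mathbb{E}^{*}}
\newcommand{\Alg}[1]{\textbf{#1}}

\title{Hypergraph Unreliability in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unreliability of a hypergraph is the probability that it becomes disconnected when each hyperedge fails independently with probability $p$. For every fixed $\delta>0$, we compute a $(1\pm\eps)$-approximation in time $O(N^{1+\delta}\eps^{-2}\log(2/\eps))$, where $N$ is the total size of the hyperedges. There is no restriction on the rank or on $p$. Almost-linear time was previously known for graphs, while the best bound for $n$-vertex hypergraphs called for order $n^2$ contraction runs on the whole input.
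\end{abstract}

\section{Introduction}

Let $G$ be a connected hypergraph with $n$ vertices, $m$ hyperedges (\emph{edges}, for short), and size $N=\sum_e|e|$. Suppose that each edge fails independently with probability $p\in(0,1)$. The \emph{unreliability} $u(G)$ is the probability that the surviving edges do not connect all the vertices. Given $\eps\in(0,1)$, the goal is to output a number between $(1-\eps)u(G)$ and $(1+\eps)u(G)$. Direct simulation does not suffice, because $u(G)$ can be exponentially small.

For graphs, three decades of work led to an almost-linear time algorithm. We show that the same is possible for hypergraphs of arbitrary rank. Here \emph{almost-linear} means $O(N^{1+\delta})$ for every fixed $\delta>0$.

\subsection{Motivation and related work}

\paragraph{Unreliability of graphs.}
Exact computation is \#P-hard \cite{Val79}. Karger \cite{Kar99} gave the first fully polynomial randomized approximation scheme (FPRAS). After several improvements \cite{HS18,Kar16}, he reached time $\widetilde O(n^2)$ and conjectured that essentially linear time is possible \cite{Kar20}. Cen, He, Li and Panigrahi \cite{CHLP24} obtained $m^{1+o(1)}+\widetilde O(n^{3/2})$, and Cen, Li and Panigrahi \cite{CLP25} obtained $m^{1+o(1)}\eps^{-O(1)}$. The last two algorithms use spanning tree packings, and approximate $u(G)$ by the expected number of failed cuts when $u(G)$ is small.

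\paragraph{Unreliability of hypergraphs.}
In a hypergraph, the expected number of failed cuts can exceed $u(G)$ by an exponential factor. The problem also contains the estimation of monotone DNF probabilities \cite{KLM89}: take a root and one vertex per term, and let each variable be an edge joining the root to the terms that contain it.

Cen, Li and Panigrahi \cite{CLP24} proved that the minimum cut determines $u(G)$ within a factor of $n^2$, and gave an approximation scheme with running time $m^{O(\log n)}$. Zheng \cite{Zhe26} recently gave the first FPRAS, which also allows a different failure probability for each edge. It runs random contraction while protecting a random pair of vertices. The resulting estimator has relative second moment at most $\binom n2$, so $O(n^2\eps^{-2})$ runs suffice. We know of no faster algorithm.

\paragraph{From coarse estimates to accurate ones.}
Our plan comes from the edge estimation algorithm of Beame, Har-Peled, Natarajan Ramamoorthy, Rashtchian and Sinha \cite{BHRRS}. They keep a short weighted list of subproblems. Each round randomly refines the subproblems into simpler ones, and then shortens the list by importance sampling, guided by a coarse estimator. The error of the coarse estimator affects the length of the list, but it does not accumulate over the rounds.

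Dell, Lapinskas and Meeks \cite{DLM22} extended this scheme to the counting of small witnesses. An earlier boosting theorem, with polynomial overhead, is due to Sinclair and Jerrum \cite{SJ89}.

\paragraph{Branching contraction.}
Recursive contraction is due to Karger and Stein \cite{KS96}, and Karger \cite{Kar16} applied it to unreliability. Treating large hyperedges specially during contraction goes back to Chandrasekaran, Xu and Yu \cite{CXY18}. Branching when a large hyperedge is drawn is an idea of Fox, Panigrahi and Zhang \cite{FPZ19}. Our analysis uses the size-biasing method for branching processes \cite{LPP95}.

\subsection{Our results}

\paragraph{A common failure probability.}
For every fixed $\delta>0$, we approximate $u(G)$ within a factor of $1\pm\eps$ in time $O(N^{1+\delta}\eps^{-2}\log(2/\eps))$; see Theorem~\ref{thm:main}(A). This is the setting of \cite{CLP24,CLP25}. The exponent of $N$ is optimal up to $\delta$, since the input must be read.

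\paragraph{Edge-dependent probabilities.}
If each edge has its own failure probability, the same algorithm is slower by at most a factor of $n$; see Theorem~\ref{thm:main}(B). This saves almost a factor of $n$ over $n^2$ passes through the input, but it is not almost-linear. Table~\ref{tab:results} lists the bounds.

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Input & Probabilities & Time, for fixed $\eps$ & Reference\\
\midrule
Graph & common & $\widetilde O(n^2)$ & \cite{Kar20}\\
Graph & common & $m^{1+o(1)}$ & \cite{CLP25}\\
Hypergraph & common & $m^{O(\log n)}$ & \cite{CLP24}\\
Hypergraph & edge-dependent & $O(n^2)$ contraction runs & \cite{Zhe26}\\
\midrule
Hypergraph & common & $O(N^{1+\delta})$ & Theorem~\ref{thm:main}(A)\\
Hypergraph & edge-dependent & $O(nN^{1+\delta})$ & Theorem~\ref{thm:main}(B)\\
\bottomrule
\end{tabular}
\caption{Approximation schemes for unreliability.}
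\label{tab:results}
\end{table}

\paragraph{Conventions.}
Arithmetic on reals, $\exp$, $\ln$, and drawing a uniform real take unit time. We fix $\delta\in(0,1/10)$ and rescale it at the end. Hidden constants depend on $\delta$, and they are very large. We assume that $N$ exceeds a suitable constant, since smaller inputs can be solved by enumeration. \emph{High probability} means probability at least $1-N^{-c}$, for any desired constant $c$.

\subsection{Overview of the algorithm}

The scheme of \cite{BHRRS} needs a refinement step and a coarse estimator. For almost-linear time, the coarse estimator must have error $N^{O(\delta)}$, whereas the minimum cut can be off by $n^2$. Closing this gap is the main task. We describe the solution informally here.

\paragraph{A population of bounded total size.}
Give each edge weight $\ln(1/p)$. Let $\ell=\ln(1/u(G))$, and let $d$ be the average weighted degree, so that $\ell\le d$. We contract edges at random and duplicate the hypergraph at rate $d$. Contracting an edge $e$ removes $|e|-1$ vertices, while $e$ adds to $|e|$ degrees. Large edges thus remove vertices about as fast as duplication creates them, but small edges can be too slow by a factor of two. We therefore contract the small edges at \emph{double speed}. This keeps the total size of all copies almost linear.

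\paragraph{Small edges can be counted twice.}
Contraction destroys the cuts that are responsible for $u(G)$, and duplication has to make up for this. What matters is the weight that these cuts \emph{share}. Suppose that many of them share small edges of total weight $x$. The unshared part of one of them fails with probability about $e^{x-\ell}$, so the unshared parts of two of them fail with probability about $e^{2x-2\ell}$. In that event the region between the two cuts is cut off, whatever happens to the shared edges. Hence $2x\le \ell\le d$, and double speed is affordable. Lemma~\ref{lem:key} makes this precise.

\paragraph{Coarse estimator.}
This argument fails only when a single cut carries a noticeable share of the unreliability of a copy. In that case, the minimum cut of the copy is already a good estimate. The coarse estimator therefore inspects the copies from time to time, and adds up the weighted failure probabilities of their minimum cuts.

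\paragraph{Giant edges.}
An edge that contains nearly all the vertices would destroy copies almost as fast as we make them. For such an edge, we build only the small contracted hypergraph and leave the original in place.

\subsection{Outline}
Section~\ref{sec:prelim} collects tools, and Section~\ref{sec:contraction} studies contraction conditioned on disconnection. Section~\ref{sec:key} proves the inequality for small edges. Section~\ref{sec:branch} defines the branching process. Section~\ref{sec:estimate} builds the coarse estimator and the overall algorithm from it. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted hypergraphs and minimum cuts}

A weighted hypergraph $H$ has $k$ vertices and a multiset of edges, each with at least two vertices. An edge $e$ has weight $w_e>0$ and fails with probability $\exp(-w_e)$. We write $\|H\|=\sum_e|e|$. The hypergraph $zH$ has all its weights multiplied by $z$. The hypergraph $H/e$ results from merging the vertices of $e$ and dropping the edges that become singletons. All hypergraphs below are connected, have size at most $N$, and have total weight at most $N^{O(1)}$.

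A \emph{cut} $C$ is a partition of the vertices into two nonempty sides, and $\partial C$ is the set of edges that meet both sides. Put
\[
u=u(H),\qquad \ell=\ln(1/u),\qquad \lambda=\min_C w(\partial C),\qquad
\sigma_e=|e|/k,\qquad d=\sum_e w_e\sigma_e .
\]
For $k\ge2$ we have $\ell\le\lambda\le d$. For $k=1$ we set $u=0$ and $\lambda=\infty$.

\begin{lemma}[\cite{CQ21,CKLPGS}; see also \cite{CLP24}]\label{lem:mincut}
If the weights are integers bounded by $N^{O(1)}$, then $\lambda(H)$ can be computed in time $\|H\|\cdot N^{o(1)}$, with high probability.
\end{lemma}

For real weights, rounding up to multiples of $1/N$ gives a value $\widetilde\lambda\in[\lambda,\lambda+1]$ in the same time.

\subsection{Importance sampling}

We use the following second-moment form of the summation reduction in \cite{BHRRS}.

\begin{lemma}\label{lem:importance}
Let $V=\sum_i v_i$, where $v_i>0$, and let $g_i\in[v_i/b,\,bv_i]$. Draw $L$ indices independently, choosing $i$ with probability $p_i=g_i/\sum_j g_j$. The sum of $v_i/(Lp_i)$ over the draws has mean $V$ and variance at most $b^2V^2/L$.
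\end{lemma}
\begin{proof}
For one draw, $v_i/p_i$ has mean $V$ and second moment $(\sum_j g_j)(\sum_i v_i^2/g_i)\le b^2V^2$.
\end{proof}

\subsection{Poisson arrivals}

Fix $H$ with $k\ge2$. For an edge $e$, let $\rho_e=u(H/e)/u(H)\in[0,1]$ and $q_e=1-\rho_e$. For a set $D$ of edges, define
\[
h_D=\sum_{e\in D}w_eq_e,\qquad J_D=\sum_{e\in D}w_e\rho_e\ln\frac1{\rho_e},\qquad I_D=h_D-J_D .
\]
We omit the subscript when $D$ is the set of all edges. Each edge contributes $w_e(1-\rho_e+\rho_e\ln\rho_e)\ge0$ to $I$. We also need
\[
\xi=\sum_e w_e\rho_e\ln\frac1{1-\sigma_e},\qquad \mu=\sum_e w_e\sigma_e(1-\sigma_e).
\]
An edge has $\rho_e=0$ exactly when it contains all the vertices. Such an edge contributes zero to $J$ and to $\xi$.

Let $P$ be the law under which each edge $e$ arrives during $[0,1]$ according to an independent Poisson process of rate $w_e$. Let $\mathcal D$ be the event that the arrivals leave $H$ disconnected. Then $P[\mathcal D]=u$, and we write $\nu=P[\,\cdot\mid\mathcal D]$. By the Mecke formula \cite{LP17}, the expected number of arrivals of $e$ under $\nu$ is $w_e\rho_e$.

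Let $P_D$ be the law obtained from $P$ by lowering the rate of each $e\in D$ to $w_e\rho_e$. Its density with respect to $P$ is $\mathcal L_D=\exp(h_D)\prod\rho_e$, where the product is over all arrivals of edges in $D$. Thus $\E_\nu\ln\mathcal L_D=I_D$. For any random variable $Y$ that is positive on $\mathcal D$, Jensen's inequality applied to $\mathcal L_DY$ gives
\begin{equation}\label{eq:jensen}
I_D+\E_\nu\ln Y\;\le\;\ell+\ln\E_{P_D}\bigl[Y\mathbf 1_{\mathcal D}\bigr].
\end{equation}

\begin{lemma}\label{lem:static}
The following hold.
\begin{enumerate}[label=(\Alph*),nosep]
\item $I\le\ell\le\lambda\le d\le I+\xi$.
\item $\mu\le2\xi$.
\item $\sum_e w_eq_e(1-\sigma_e)\le J+\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking $Y=1$ in \eqref{eq:jensen} gives $I\le\ell$. Next, we have $1-y\le(1-\rho+\rho\ln\rho)+\rho\ln(1/y)$, because $\rho\ln(\rho/y)\ge\rho-y$. Apply this to every edge and sum with weights $w_e$. The choice $y=1-\sigma_e$ gives $d\le I+\xi$, which completes (A). The choice $y=(1-\sigma_e)^2$ gives $d+\mu\le I+2\xi$, and (B) follows since $I\le d$. The sum in (C) equals $h-d+\sum_e w_e\rho_e\sigma_e$, which is at most $(h-I)+\xi$.
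\end{proof}

\section{Random contraction conditioned on disconnection}\label{sec:contraction}

Give each edge a \emph{speed} $\theta_e\in\{1,2\}$, which may depend on $|e|$ and on the current number of vertices. In the \emph{contraction process} $(H_t)_{t\ge0}$ with $H_0=H$, the weights decay as $\dot w_e=-\theta_ew_e$, and $e$ is contracted at rate $\theta_ew_e$. The \emph{drift} of a quantity is its instantaneous expected rate of change. The expected change up to a bounded stopping time is the expected integral of the drift. Inside such integrals, parameters refer to the current hypergraph.

Conditioning on whether $e$ fails shows that $\partial u/\partial w_e=u(H/e)-u(H)$. Decay and contraction therefore cancel, and $u(H_t)$ is a martingale. So is $u(H_t/e)$, for every fixed edge $e$.

The \emph{conditioned process} is obtained by weighting each path up to time $t$ by $u(H_t)/u(H)$. We write $\Es$ for its expectation. It contracts $e$ at rate $\theta_ew_e\rho_e$, and it never reaches a single vertex. In the conditioned process,
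\begin{equation}\label{eq:driftu}
\text{the drift of $\ln u$ is}\quad \sum_e\theta_ew_e(q_e+\rho_e\ln\rho_e).
\end{equation}

\begin{lemma}\label{lem:budget}
For any speeds, the following hold.
\begin{enumerate}[label=(\Alph*),nosep]
\item $\Es\int_0^\infty\xi\,dt\le2\ln k$.
\item $\ell(H)\le h(H)$, and $\Es\int_0^\infty J\,dt\le h(H)-\ell(H)$.
\item $\lambda(H)\le\ell(H)+2\ln k$.
\end{enumerate}
\end{lemma}
Part (C) is the bound of \cite{CLP24}, stated for weighted hypergraphs.
\begin{proof}
(A) Contracting $e$ multiplies $\binom k2$ by $\frac{k-|e|}{k}\cdot\frac{k-|e|+1}{k-1}\le1-\sigma_e$. In the conditioned process, the nonnegative quantity $\ln\binom k2$ thus has drift at most $-\xi$.

(B) We have $hu=\sum_e w_e\bigl(u(H)-u(H/e)\bigr)$, and each difference in parentheses evolves as a martingale. In the unconditioned process, $hu$ therefore has drift $-u\sum_e\theta_ew_eq_e$. Equivalently, $h$ has drift $-\sum_e\theta_ew_eq_e$ in the conditioned process. By \eqref{eq:driftu}, $h-\ell$ has drift $-\sum_e\theta_ew_e\rho_e\ln(1/\rho_e)\le-J$. Both $h$ and $\ell$ lie between zero and the total weight, which tends to zero. Letting $t\to\infty$ proves both claims.

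(C) Use unit speeds, so that $\lambda(H_t)\ge e^{-t}\lambda(H)$. By \eqref{eq:driftu}, Lemma~\ref{lem:static}(A) and part (A),
\[
\ell(H)=\Es\int_0^\infty I\,dt\ge\Es\int_0^\infty\bigl(\lambda(H_t)-\xi\bigr)\,dt\ge\lambda(H)-2\ln k. \qedhere
\]
\end{proof}

The minimum cut may be a poor estimate of $u$, but it does predict how $u$ responds to a slight scaling of the weights.

\begin{lemma}\label{lem:scale}
There is a constant $s\in(0,\delta/2]$, depending only on $\delta$, such that the following hold.
\begin{enumerate}[label=(\Alph*),nosep]
\item For all $z\in[1,1+s]$, we have $N^{-\delta}\le e^{(z-1)\lambda(H)}u(zH)/u(H)\le N^{\delta}$.
\item If $z$ is uniform in $[1,1+s]$, then $h(zH)-\ell(zH)\le(80/s)\ln N$ with probability at least $9/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_1=6/\delta$ and $s=e^{-t_1}/t_1$, and write $\lambda=\lambda(H)$. The derivative of $\ell(zH)/z$ is $(h(zH)-\ell(zH))/z^2$, which is nonnegative. For $z\ge1$, Lemma~\ref{lem:budget}(C) therefore places $\ell(zH)/z$ in $[\lambda-2\ln k,\lambda]$. Hence $\int_1^{1+s}(h(zH)-\ell(zH))\,dz\le8\ln k$, and Markov's inequality gives (B). Monotonicity also gives $\ell(zH)\ge\ell(H)+(z-1)(\lambda-2\ln k)$, which implies the upper bound in (A).

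For the lower bound, use unit speeds. By Lemmas~\ref{lem:static}(A) and~\ref{lem:budget}(A), there is a time $t\in(0,t_1]$ with
\[
\Es[\lambda(H_t)-\ell(H_t)]\le 2\ln k/t_1 .
\]
The unconditioned process has at least two vertices at time $t$ with probability $u((1-e^{-t})H)$. Thus
\[
\Es\ell(H_t)\le\ln\Es\frac1{u(H_t)}=\ln\frac{u((1-e^{-t})H)}{u(H)}\le e^{-t}\lambda+2\ln k ,
\]
where the last step uses Lemma~\ref{lem:budget}(C) and $u(H)\ge e^{-\lambda}$. Put $y=(z-1)e^t\le1/t_1$. Splitting the arrival rate $zw_e$ as $(1-e^{-t})w_e+(1+y)e^{-t}w_e$ shows that
\[
u(zH)=\E\,u\bigl((1+y)H_t\bigr)\ge u(H)\,\Es\exp\bigl(\ell(H_t)-(1+y)\lambda(H_t)\bigr).
\]
By Jensen's inequality,
\[
\ln\frac{u(zH)}{u(H)}\ge-(1+y)\frac{2\ln k}{t_1}-y(e^{-t}\lambda+2\ln k)\ge-(z-1)\lambda-\delta\ln k. \qedhere
\]
\end{proof}

\section{Counting the small edges twice}\label{sec:key}

Set $\gamma=8^{-1/\delta}$ and $R=\lceil4/(\delta\gamma)\rceil$. An edge $e$ is \emph{giant} if $k-|e|<\gamma(k-1)$. It is \emph{small} if it is not giant and $|e|\le R$. Let $K$ be the set of giant edges, and let $F$ be the set of small edges. A giant edge has $1-\sigma_e<\gamma$, and any other edge has $1-\sigma_e\ge\gamma/2$. Consequently,
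\begin{equation}\label{eq:mu}
\sum_{e\notin K}w_e\sigma_e+\sum_{e\in K}w_e(1-\sigma_e)=O(\mu).
\end{equation}

The next lemma strengthens the inequality $I\le\ell$. Its last term is significant only when some single cut is likely to fail, given disconnection.

\begin{lemma}\label{lem:key}
For every constant $\eta>0$ and every $H$ with $k\ge2$,
\[
I+I_F\;\le\;\ell+J_K+\eta(J+\xi)+O(\log\log N)+O(\log^3N)\cdot\max_C\frac{w(\partial C\setminus K)\,e^{-w(\partial C)}}{u}.
\]
The hidden constants may depend on $\eta$.
\end{lemma}
\begin{proof}
Let $\kappa\in(0,1)$ be a small constant, chosen at the end, and let $A=\lceil R/\kappa\rceil$. Put $\bar h=h-h_K$. By Lemma~\ref{lem:static}(C),
\begin{equation}\label{eq:hbar}
h_F\le\bar h\le(2/\gamma)(J+\xi).
\end{equation}

\emph{Classes of cuts.} For a cut $C$, define
\[
a(C)=\sum_{e\in\partial C}w_e\rho_e,\qquad
b(C)=\sum_{e\notin\partial C}w_eq_e,\qquad
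f(C)=\sum_{e\in\partial C\cap F}w_eq_e ,
\]
and let $c(C)=w(\partial C)-f(C)=a(C)+h-b(C)-f(C)$. A cut is \emph{alive} at time $t$ if no edge that crosses it has arrived in $[0,t]$. An alive cut dies at rate $c(C)$ under $P_F$. It dies at rate $a(C)$ under $P_E$, where $E$ is the set of all edges.

Put two cuts in the same \emph{class} if $\lfloor\log_{1+\kappa}(1+\cdot)\rfloor$ takes the same value on them for each of $a$, $b$ and $f$. There are $Q=O(\log^3N)$ classes. For a given class, let $a$, $b$ and $c$ denote the minima of these functions over the class. Every cut $C$ of the class satisfies
\begin{equation}\label{eq:class}
a(C)\le a+\kappa(1+a),\qquad b(C)\le1+2b,\qquad c(C)\le c+\kappa(3+a+b+\bar h).
\end{equation}
Let $\tau$ be the first time at which fewer than $2^A$ cuts of the class are alive, with $\tau=1$ if there is no such time. Given the arrivals up to time $\tau$, the probability that some cut of the class is alive at time $1$ is at most
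\begin{equation}\label{eq:survive}
2^Ae^{-(1-\tau)a}\ \text{ under }P_E,\qquad\text{and}\qquad 2^Ae^{-(1-\tau)c}\ \text{ under }P_F .
\end{equation}

On the event $\mathcal D$, choose a cut $S$ that is alive at time $1$, by any fixed rule. Inside $\E_\nu$, the class parameters refer to the class of $S$. If $e\notin\partial S$, then the arrivals together with $e$ leave $H$ disconnected, and the latter event has $\nu$-probability $\rho_e$. Hence
\begin{equation}\label{eq:b}
\E_\nu b\le\E_\nu b(S)\le\sum_e w_eq_e\rho_e\le J .
\end{equation}
Apply \eqref{eq:jensen} with $D=E$ and $Y=e^{(1-\tau)a}$. Summing \eqref{eq:survive} over the classes gives
\begin{equation}\label{eq:first}
\E_\nu[(1-\tau)a]\le\ell-I+\ln(Q2^A).
\end{equation}

\emph{Many alive cuts yield a cut with small $f$.} Fix a class, and set $\Delta=5\kappa(1+b+\bar h)$. We claim that for all $t\in[0,1)$,
\begin{equation}\label{eq:tail}
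P_F[\tau>t]\le u\cdot\exp\bigl((1-t)(c+(1+2\kappa)a)+\Delta\bigr).
\end{equation}
Suppose that $\tau>t$. Start with the partition of the vertices that has one part. Repeatedly pick a cut of the class that is alive at time $t$ and splits some part, and use it to split \emph{that part only}. Such a cut exists while there are fewer than $A$ parts, since fewer than $2^A$ cuts then split no part. We obtain $A$ parts from cuts $C_1,\dots,C_{A-1}$. Each part is an intersection of sides of alive cuts, so it defines an alive cut.

Suppose that $e$ crosses $i$ of the cuts $C_j$, and let $\pi_e=i/(A-1)$. Then $e$ meets at most $i+1$ parts, and if $i=0$ it lies inside one part. Since $(i+1)/A=\pi_e+(1-\pi_e)/A$, the cut $Z$ defined by a uniformly random part satisfies
\[
\Pr[e\in\partial Z]\le\pi_e+\min\Bigl\{\pi_e,\frac{1-\pi_e}A\Bigr\}\le\pi_e+\rho_e\pi_e+q_e\frac{1-\pi_e}{A}.
\]
Multiply this by the rate of $e$ under $P_F$, which is at most $w_e$, and sum over $e$. It follows that the mean of $c(Z)$ is at most the average of $c(C_j)+a(C_j)+b(C_j)/A$ over $j$. A small edge meets at most $R$ parts, so the mean of $f(Z)$ is at most $Rh_F/A\le\kappa\bar h$. By \eqref{eq:class}, some choice of $Z$ has
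\[
(1-t)c(Z)+f(Z)\le(1-t)(c+(1+2\kappa)a)+\Delta .
\]
This choice is determined by the arrivals up to time $t$.

Now superimpose on the $P_F$-process independent arrivals of each $e\in F$, at rate $w_eq_e$ throughout $[0,1]$. The combined process has law $P$. Given the $P_F$-process up to time $t$, the cut $Z$ is alive at time $1$ in the combined process with probability $\exp(-(1-t)c(Z)-f(Z))$. In that case $\mathcal D$ occurs. As $P[\mathcal D]=u$, this proves \eqref{eq:tail}.

\emph{Integrating over $\tau$.} Call a class \emph{rich} if it has at least $2^A$ cuts, so that $\tau>0$. Consider a rich class. If a giant edge $e$ arrives at time $\tau<1$, let $\zeta=\rho_e$. Otherwise let $\zeta=1$.

At any time before $\tau$, fix $2^A$ alive cuts of the class. An arrival that triggers $\tau$ must cross one of them. Under $P_F$, the rate of such arrivals, weighted by $\zeta$, is therefore at most $2^A\max_C(a(C)+\bar h)\le2^A(1+2a+\bar h)$, where $C$ ranges over the class. Also, $P_F[\tau=1]\le ue^\Delta$ by \eqref{eq:tail}. Using \eqref{eq:tail} once more,
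\begin{align}
\E_{P_F}\Bigl[\zeta\,e^{-(1-\tau)(c+(1+3\kappa)a)-\Delta}\Bigr]
&\le u\Bigl(1+2^A(1+2a+\bar h)\int_0^1e^{-(1-t)\kappa a}\,dt\Bigr)\notag\\
&\le u\,2^A(2+2/\kappa+\bar h).\label{eq:rich}
\end{align}

\emph{The second use of Jensen's inequality.} Define
\[
Y=\begin{cases}
\zeta\,e^{-(1-\tau)(1+3\kappa)a-\Delta}&\text{if the class of $S$ is rich,}\\
e^{-f(S)}&\text{otherwise.}
\end{cases}
\]
By \eqref{eq:survive} and \eqref{eq:rich}, a rich class contributes at most $u\,4^A(2+2/\kappa+\bar h)$ to $\E_{P_F}[Y\mathbf 1_{\mathcal D}]$. Any other class has fewer than $2^A$ cuts, and each of them contributes at most $e^{-f(C)-c(C)}=e^{-w(\partial C)}\le u$. Thus \eqref{eq:jensen}, with $D=F$, gives
\begin{align*}
I_F\le{}&(1+3\kappa)\,\E_\nu[(1-\tau)a]+\E_\nu\ln(1/\zeta)+\E_\nu\Delta\\
&+Q2^A\max_C\frac{f(C)e^{-w(\partial C)}}u+\ln\bigl(Q4^A(2+2/\kappa+\bar h)\bigr).
\end{align*}
Here we set $\zeta=1$ for classes that are not rich, and we used $\nu[S=C]\le e^{-w(\partial C)}/u$.

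We bound the five terms in order. By \eqref{eq:first} and $\ell-I\le h-I=J$, the first is at most $\ell-I+3\kappa J+O(\log\log N)$. The second is at most the expected sum of $\ln(1/\rho_e)$ over all giant arrivals, which is $J_K$. The third is at most $5\kappa(1+J+\bar h)$, by \eqref{eq:b}. In the fourth, $f(C)\le w(\partial C\setminus K)$. The fifth is at most $\kappa\bar h+O(\log\log N)$. By \eqref{eq:hbar}, a sufficiently small $\kappa$ yields the lemma.
\end{proof}

\section{The branching process}\label{sec:branch}

\subsection{Definition}

The process $\Alg{Branch}(H,\theta)$ takes a hypergraph $H$ with $d(H)\ge1$ and a parameter $\theta\in\{1,2\}$. It runs for at most $T=8/\delta$ units of continuous time. It maintains \emph{particles}, each consisting of a hypergraph and a multiplier $\alpha$. Initially there is one particle, $(H,1)$.

In a particle, giant and small edges have speed $\theta_e=\theta$, and the other edges have speed $1$. The \emph{birth rate} of a particle at time $t$ is
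\[
\beta=\min\bigl\{d+(\theta-1)w(K),\ \Lambda e^{-t}\bigr\},\qquad\text{where }\Lambda=e^T\bigl(2d(H)+7\ln N\bigr).
\]
Here $d$ and $K$ refer to the current hypergraph of the particle, while $\Lambda$ is fixed. Particles evolve independently, by the following rules.
\begin{enumerate}[label=(\roman*)]
\item The weights and the multiplier decay as $\dot w_e=-\theta_ew_e$ and $\dot\alpha=-\beta\alpha$.
\item Each edge $e$ \emph{fires} at rate $\theta_ew_e$, and is then contracted. If $e$ is giant, then with probability $\min\{1,\beta/(\theta w(K))\}$ the contracted hypergraph becomes a new particle instead, and the parent is unchanged.
\item The particle is duplicated at rate $(\beta-\theta w(K))_+$.
\item A particle is \emph{inspected} when it is born by (ii) or (iii), after a giant edge is contracted in it, and at the times of a Poisson clock of rate $1$.
\end{enumerate}
A new particle inherits its parent's multiplier. Particles with one vertex are discarded. We will \emph{stop} particles according to rules that depend only on their own ancestry, and at time $T$ at the latest. An inspection caused by the event that stops a particle still takes place.

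The \emph{value} of a particle $(H',\alpha)$ is $x=\alpha\,u(H')/u(H)$. A birth in (ii) amounts to a duplication followed by a contraction in one copy, and the total rate of births in (ii) and (iii) is $\beta$. The decay of $\alpha$ cancels these births in expectation. So, for any function $\phi$ of the ancestral path, a particle's contribution to the drift of $\sum\alpha\phi$ is $\alpha$ times the drift of $\phi$ in the contraction process. This gives the usual many-to-one identity
\begin{equation}\label{eq:many}
\E\sum_{\text{stopped particles}}x\cdot\phi(\text{ancestral path})=\Es\phi(\text{stopped path}).
\end{equation}
The same identity holds for integrals over time. In particular, the stopped particles have expected total value $1$. We also note that, by \eqref{eq:mu}, the duplication rate is at most $(d-w(K))_+=O(\mu)$.

\subsection{Cost and variance}

When $\theta=1$, we always stop a particle as soon as its number of vertices $k'$ satisfies $k'-1\le(k(H)-1)/2$.

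\begin{lemma}\label{lem:cost}
Let $H$ have $k_0$ vertices, and measure each particle of $\Alg{Branch}(H,\theta)$ at its birth.
\begin{enumerate}[label=(\Alph*),nosep]
\item The expected total number of vertices of the particles is $O(k_0^{1+\delta})$.
\item If all the weights of $H$ are equal, then the expected total size of the particles, and the expected time to simulate the process, are $\|H\|N^{\delta+o(1)}$. For arbitrary weights, both are $k_0N^{1+\delta+o(1)}$.
\end{enumerate}
The time bounds include a minimum cut computation at every inspection.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:activity}
\E\int\sum_{\text{running particles}}k\mu\;dt=O(k_0^{1+\delta}).
\end{equation}
For a function $\psi$ of the number of vertices with $\psi(1)=0$, a particle contributes
\[
\beta\psi(k)-\sum_e\theta_ew_e\bigl(\psi(k)-\psi(k-|e|+1)\bigr)
\]
to the drift of the sum of $\psi$ over all particles.

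For $\theta=1$, take $\psi=\binom k2^2$. Contracting $e$ multiplies $\psi$ by at most $(1-\sigma_e)^2$, and $\beta\le d$. The contribution is thus at most $-\mu\psi$. Running particles have $\psi(k)\ge\psi(k_0)/16$, so $\E\int\sum\mu\,dt\le16$. This gives \eqref{eq:activity}.

For $\theta=2$, take $\psi=(k-1)^{1+\delta}$, and let $y_e=(k-|e|)/(k-1)$. Suppose that $e$ is not giant. Then $1-y_e^{1+\delta}\ge(1-y_e)(1+\delta y_e)\ge(1-y_e)(1+\delta\gamma)$. Also, $\theta_e(1-y_e)\ge\theta_e(1-1/|e|)\sigma_e\ge(1-1/R)\sigma_e$, which is where the double speed of small edges is needed. Hence
\[
\theta_e(1-y_e^{1+\delta})\ge(1+\delta\gamma/2)\,\sigma_e .
\]
If $e$ is giant, then $2y_e^{1+\delta}\le y_e/4\le(1-\sigma_e)/2$, and hence
\[
\theta_e(1-y_e^{1+\delta})\ge1+\sigma_e+(1-\sigma_e)/2 .
\]
Since $\beta\le d+w(K)$, the contribution is at most $-(\delta\gamma/2)\mu\psi$. Again \eqref{eq:activity} follows.

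(A) Duplications create vertices at rate $O(k\mu)$. A child created by a giant edge $e$ has at most $2(k-|e|)$ vertices, unless it is discarded. By \eqref{eq:mu}, these children also create vertices at rate $O(k\mu)$. Now apply \eqref{eq:activity}.

(B) For arbitrary weights, the size bound follows from (A), since each particle has size at most $N$. Suppose instead that all the initial weights equal $w_0$. All weights then remain $\Omega(w_0)$, so a particle has size $O(kd/w_0)$.

Duplication occurs only when $w(K)\le\Lambda$, in which case $d\le\Lambda+O(\mu)$. Its rate is at most $\min\{\Lambda,O(\mu)\}$. Duplications thus create size at rate $O(\Lambda k\mu/w_0)$.

A child created by a giant edge $e$ has size at most $2\sum_{v\notin e}\deg(v)$, where $\deg(v)$ counts the edges at $v$. Separating the giant edges at $v$ from the others, and using \eqref{eq:mu},
\[
\sum_{e\in K}w_e\sum_{v\notin e}\deg(v)\le O\Bigl(\frac{w(K)}{w_0}\Bigr)\Bigl(\sum_{e\in K}w_e(k-|e|)+\sum_{e\notin K}w_e|e|\Bigr)=O\Bigl(\frac{w(K)\,k\mu}{w_0}\Bigr).
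\]
A firing creates a child with probability at most $\Lambda/w(K)$, so these children also create size at rate $O(\Lambda k\mu/w_0)$. Since $d(H)\ge1$ and $k_0d(H)=w_0\|H\|$, we have $k_0\Lambda/w_0=O(\|H\|\log N)$. The size bound follows from \eqref{eq:activity}.

It remains to describe the simulation. Each vertex stores a dictionary of its edges, and a contraction merges smaller dictionaries into larger ones. Edges are kept ordered by size, so we can tell when an edge becomes small, giant or spanning. Between two decreases of its size, an edge changes type at most twice. For each type, we store the rescaled weights $w_e\exp(\theta_et)$ in a sampling tree, together with the sums needed for $d$ and $w(K)$. From the first time that an edge is giant, we also keep the list of vertices outside it. This list is built in time $O(|e|)$, and afterwards it only loses entries. Over the life of a particle, this work is near-linear in its size at birth.

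Using the list, a child is built in time near-linear in $\sum_{v\notin e}\deg(v)$, which is the quantity bounded above. We skip the firings that would only create a discarded child. Between events, the integrated rate of the remaining firings and duplications is a piecewise quadratic function of $e^{-t}$, with $O(1)$ pieces. The next event can therefore be sampled in $O(\log N)$ time. Finally, a particle is inspected $O(\log N)$ times in expectation, since each giant contraction at least halves $k-1$. Lemma~\ref{lem:mincut} bounds the cost of each inspection.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $W$ be the sum of the values of the particles at all inspections, plus the values of all stopped particles. Then $\E W=O(\log N)$. If no value ever exceeds $N^\delta$, then $\E W^2=O(N^\delta\log^3N)$.
\end{lemma}
\begin{proof}
A particle of value $x$ generates inspected value at rate $x\cdot O(1+\mu+\sum_{e\in K}w_e\rho_e)$. This is $x\cdot O(1+\xi)$, by Lemma~\ref{lem:static}(B) and the definition of $\xi$. By \eqref{eq:many} and Lemma~\ref{lem:budget}(A), there is thus a number $B=O(\log N)$, with $B\ge1$, for which the following holds at all times. The future terms of $W$ that come from a particle of value $x$ and its descendants have expected sum at most $Bx$. In particular, $\E W\le B$.

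Expand $W^2$ as a sum over pairs of terms. A term $x$, paired with itself and with the later terms descending from it, contributes at most $x^2+2Bx^2\le3BN^\delta x$ in expectation. Every other pair separates at a birth. Let the parent and the child have values $x$ and $x'$ at that moment. Their futures are independent, so these pairs contribute at most $2B^2xx'\le2B^2N^\delta x'$. The value $x'$ is itself a term of $W$. Altogether, $\E W^2\le5B^3N^\delta$.
\end{proof}

\section{Unreliability estimation}\label{sec:estimate}

\subsection{The coarse estimator}

Run $\Alg{Branch}(H,2)$ until time $T$. When a particle $(H',\alpha)$ is inspected, \emph{record} the number $\alpha e^{-\lambda(H')}$. A record divided by $u(H)$ is at most the value of the particle, so Lemma~\ref{lem:moment} bounds the records from above.

For a lower bound, we stop a particle as soon as its value leaves the interval $(N^{-3},N^\delta)$. This rule is used only in the analysis. Values jump only downwards, so no value then exceeds $N^\delta$. Let $W'$ be the sum of the records made under this rule, divided by $u(H)$.

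\begin{claim}\label{clm:lower}
If $h(H)-\ell(H)\le(80/s)\ln N$, then $\E W'\ge N^{-\delta}$.
\end{claim}
\begin{proof}
A particle $(H',\alpha)$ produces records at expected rate $\alpha\Phi$, where
\[
\Phi=\bigl(1+(\beta-2w(K))_+\bigr)e^{-\lambda(H')}+2\sum_{e\in K}w_e\exp(-\lambda(H'/e)).
\]
Follow the value $x$ along the conditioned process, and let $\tau\le T$ be the time at which it is stopped. By \eqref{eq:many}, we have $\E W'=\Es\int_0^\tau(\Phi/u)\,dt$. By \eqref{eq:driftu}, the drift of $\ln x$ is $I+I_F+I_K-\beta$. Put $c_0=2+80/s$ and $\eta=\delta/(2c_0)$. We show that before time $\tau$,
\begin{equation}\label{eq:drift}
I+I_F+I_K-\beta\;\le\;-\tfrac\delta2\ln N+\eta(J+\xi)+2N^\delta\,\Phi/u .
\end{equation}

First suppose that $\beta=\Lambda e^{-t}$. Since $x>N^{-3}$ and $\alpha\le1$, the current $\ell$ is at most $d(H)+3\ln N$. The drift is then at most $2\ell-\beta\le-\ln N$, and \eqref{eq:drift} holds.

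Otherwise, $\beta=d+w(K)\ge\lambda+w(K)$. For every cut $C$,
\[
w(\partial C\setminus K)=\bigl(w(\partial C)-\lambda\bigr)+\bigl(\lambda-w(K)\bigr)+w(K\setminus\partial C).
\]
Multiply by $e^{-w(\partial C)}$. The first term becomes at most $e^{-\lambda}$, and the second at most $(\beta-2w(K))_+e^{-\lambda}$. The third becomes at most the sum over $K$ in $\Phi$, because $C$ survives the contraction of any edge outside $\partial C$. Hence $w(\partial C\setminus K)e^{-w(\partial C)}\le\Phi$. Also, $I_K\le w(K)-J_K$. By Lemma~\ref{lem:key}, the drift is at most
\[
I+I_F-J_K-\lambda\le\ell-\lambda+\eta(J+\xi)+O(\log\log N)+O(\log^3N)\,\Phi/u .
\]
Finally, $\ell-\lambda\le\ln(\Phi/u)\le N^\delta\Phi/u-\delta\ln N$. This proves \eqref{eq:drift}.

By Lemma~\ref{lem:budget} and the hypothesis, $\Es\int_0^\tau(J+\xi)\,dt\le c_0\ln N$. Let $\pi$ be the probability that $\tau=T$ in the conditioned process. Integrating \eqref{eq:drift}, with $T=8/\delta$, gives
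\begin{equation}\label{eq:upper}
\Es\ln x_\tau\le-4\pi\ln N+\tfrac\delta2\ln N+2N^\delta\,\E W' .
\end{equation}

On the other hand, by \eqref{eq:many}, $\Es[1/x_\tau]$ is the expected number of stopped particles. This is at most $N^2$, by Lemma~\ref{lem:cost}(A). Therefore the event $x_\tau\le N^{-3}$ has probability at most $1/N$, and $\Es(\ln(N^{-3}/x_\tau))_+\le1/N$. Outside this event and the event $\tau=T$, we have $x_\tau=N^\delta$. Thus
\[
\Es\ln x_\tau\ge\delta\ln N-4(\pi+1/N)\ln N-1/N .
\]
Comparing with \eqref{eq:upper}, we get $2N^\delta\,\E W'\ge\frac\delta2\ln N-o(1)\ge2$.
\end{proof}

\begin{lemma}[Coarse estimator]\label{lem:coarse}
Given $H$ with $k\ge2$, one can compute a number in $[N^{-3\delta}u(H),\,N^{3\delta}u(H)]$, with probability at least $2/3$. The expected time is $\|H\|N^{5\delta+o(1)}$ if all the weights are equal, and $kN^{1+5\delta+o(1)}$ in general.
\end{lemma}
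\begin{proof}
If $d(H)<1$, then $u(H)\ge1/e$, and we output $1$. Otherwise, pick $z$ uniformly from $[1,1+s]$. Run $\Alg{Branch}(zH,2)$ independently $\lceil N^{4\delta}\rceil$ times, using $\widetilde\lambda$ in place of $\lambda$ in the records. Let $g$ be the sum of the records of a run, averaged over the runs. Output $g\,e^{(z-1)\widetilde\lambda(H)}$.

With high probability all minimum cut computations succeed, and each record changes by a factor of at most $e$. By Lemma~\ref{lem:moment} and Markov's inequality, $g\le O(\log N)\,u(zH)$ with probability at least $9/10$.

By Lemma~\ref{lem:scale}(B), Claim~\ref{clm:lower} applies to $zH$ with probability at least $9/10$. In that case $\E W'\ge N^{-\delta}$, while $\E W'^2=O(N^\delta\log^3N)$ by Lemma~\ref{lem:moment}. Stopping particles only removes records. Chebyshev's inequality therefore gives $g\ge N^{-\delta}u(zH)/(2e)$, with probability $1-o(1)$.

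Lemma~\ref{lem:scale}(A) converts these two bounds into the stated ones. The running time follows from Lemma~\ref{lem:cost}.
\end{proof}

\subsection{The refinement step}

\begin{lemma}\label{lem:refine}
Let $d(H)\ge1$. Run $\Alg{Branch}(H,1)$, stopping each particle when $k-1$ has halved, or at time $\ln(1+s)$. Let $(H_i,\alpha_i)$ be the stopped particles. Then $\sum_i\alpha_iu(H_i)$ has mean $u(H)$ and second moment $O(N^\delta\log^3N)\,u(H)^2$. If $H$ has equal weights, then so does each $H_i$.
\end{lemma}
\begin{proof}
The mean is given by \eqref{eq:many}. Let $(H',\alpha)$ be a particle at time $t$. All speeds are $1$, so $H'$ is a contraction of $e^{-t}H$. This proves the statement about weights. It also shows that $\beta\ge e^{-t}\lambda(H)$ at all times, and so $\alpha\le\exp(-(1-e^{-t})\lambda(H))$. Lemma~\ref{lem:scale}(A), applied to $e^{-t}H$ with $z=e^t$, gives
\[
u(H')\le u(e^{-t}H)\le N^\delta\exp\bigl((1-e^{-t})\lambda(H)\bigr)\,u(H).
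\]
Every value is thus at most $N^\delta$, and Lemma~\ref{lem:moment} applies.
\end{proof}

\subsection{The overall approximation algorithm}

\subsubsection{The three steps of a round}

We now run the loop of Beame et al.\ \cite{BHRRS}, keeping their names for its steps. The state consists of an accumulator, initially zero, and a list of pairs $(H,\alpha)$, initially just $(G,1)$. Set $r=\lceil N^{2\delta}\rceil$ and $L=\lceil N^{7\delta}\rceil$. While the list is nonempty, perform the following steps.
\begin{enumerate}[label=(\Alph*)]
\item \Alg{Cleanup}. Remove every pair $(H,\alpha)$ with $d(H)<1$. For each of them, simulate the edge failures $r$ times, and add $\alpha$ times the fraction of disconnected outcomes to the accumulator.
\item \Alg{Refine}. For every remaining pair $(H,\alpha)$, apply Lemma~\ref{lem:refine} independently $r$ times. Replace the pair by all the resulting pairs $(H_i,\alpha\alpha_i/r)$.
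\item \Alg{Reduce}. If the list has more than $L$ pairs, estimate each $\alpha\,u(H)$ using the median of $O(\log(N/\eps))$ runs of Lemma~\ref{lem:coarse}. Draw $L$ pairs as in Lemma~\ref{lem:importance}, and divide the multiplier of each drawn pair by $Lp_i$. The drawn pairs form the new list.
\end{enumerate}
One execution of this loop is a \emph{trial}. It outputs the final accumulator.

\subsubsection{Analysis}

\paragraph{Number of rounds.}
Along any line of descent, each \Alg{Refine} either halves $k-1$ or divides all the weights by $1+s$. Once the total weight is below $1$, the pair is removed by \Alg{Cleanup}. There are thus $O(\log N)$ rounds.

\paragraph{Mean and variance.}
Consider an idealized trial, in which every median that misses the interval of Lemma~\ref{lem:coarse} is replaced by the true value. Let $V$ be the accumulator plus the sum of $\alpha\,u(H)$ over the list. Initially $V=u(G)$, and at the end $V$ is the output.

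Every step preserves $V$ in conditional expectation. Its conditional variance, divided by $V^2$, is at most $e/r$ for \Alg{Cleanup}, since the removed hypergraphs have $u\ge1/e$. It is $O(N^\delta\log^3N)/r$ for \Alg{Refine}, by Lemma~\ref{lem:refine}. It is at most $N^{6\delta}/L$ for \Alg{Reduce}, by Lemma~\ref{lem:importance}. All three are at most $N^{-\delta/2}$. The output therefore has mean $u(G)$ and second moment at most
\[
(1+N^{-\delta/2})^{O(\log N)}\,u(G)^2\le2u(G)^2 .
\]

\paragraph{Running time.}
A round starts with at most $L$ pairs. Suppose that the input has equal weights. By Lemma~\ref{lem:cost}(B), \Alg{Refine} produces hypergraphs of expected total size $LrN^{1+\delta+o(1)}$. By Lemma~\ref{lem:coarse}, a trial then takes expected time $N^{1+15\delta+o(1)}\log(2/\eps)$.

For arbitrary weights, \Alg{Refine} produces $O(Lr\,n^{1+\delta})$ vertices in expectation, by Lemma~\ref{lem:cost}(A). A trial then takes expected time $nN^{1+15\delta+o(1)}\log(2/\eps)$.

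\paragraph{Probability of success.}
Average $\lceil20\eps^{-2}\rceil$ trials, and abort if the time exceeds $20$ times the bound on its expectation. For idealized trials, the inequalities of Chebyshev and Markov show that this gives a $(1\pm\eps)$-approximation with probability at least $9/10$.

The expected number of medians is $N^{O(1)}\eps^{-2}$, and each one fails with probability at most $\eps^2N^{-c}$, for a constant $c$ of our choice. The real and the idealized trials thus agree with high probability. Taking the median of $O(\log N)$ such averages gives a high probability of success.

\subsubsection{The overall result}

\begin{theorem}\label{thm:main}
Fix $\delta>0$. Let $G$ be a hypergraph with $n$ vertices and size $N$, and let $\eps\in(0,1)$. One can compute a $(1\pm\eps)$-approximation to the unreliability of $G$, with high probability, within the following time bounds.
\begin{enumerate}[label=(\Alph*),nosep]
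\item $O(N^{1+\delta}\eps^{-2}\log(2/\eps))$, if all edges fail with the same probability $p\in(0,1)$.
\item $O(nN^{1+\delta}\eps^{-2}\log(2/\eps))$, if each edge $e$ has its own failure probability $p_e\in[2^{-N^{O(1)}},1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $G$ is disconnected, the answer is $1$. Otherwise, set $w_e=\ln(1/p_e)$ and run the algorithm above, with $\min\{\delta,1\}/16$ in place of $\delta$. This proves (B), and it proves (A) whenever $\ln(1/p)=O(m)$.

If $\eps<2^{-m}$, we can afford to enumerate all sets of failed edges. So assume that $\eps\ge2^{-m}$, and let $p_0=\eps2^{-m}/10$, so that $\ln(1/p_0)=O(m)$. Only the case $p<p_0$ remains. Let $j$ be the least number of edges whose removal disconnects $G$, which is given by Lemma~\ref{lem:mincut}. Let $M\ge1$ be the number of disconnecting sets of $j$ edges. Then
\[
M(1-mp)\le u(G)/p^{\,j}\le M+2^mp .
\]
So $u(G)/p^{\,j}$ lies in $(1\pm\eps/10)M$ for every $p\le p_0$. It suffices to run the algorithm with probability $p_0$ and accuracy $\eps/2$, and to multiply the result by $(p/p_0)^j$.
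\end{proof}

\section{Conclusions}\label{sec:conclusion}

Hypergraph unreliability can be approximated in almost-linear time, for every rank and every common failure probability. The scheme of \cite{BHRRS} reduces the problem to coarse estimation. The coarse estimate comes from the minimum cuts of randomly contracted copies, whose total size is almost linear because small edges can be contracted at double speed.

\subsection{Open directions}

The main remaining question is whether the factor $n$ in Theorem~\ref{thm:main}(B) can be removed. The number of vertices in the branching process is almost linear for all weights, but very light edges can survive in many particles at once. It is also open whether $N^\delta$ can be replaced by a polylogarithmic factor for hypergraphs. With our approach, this would require much sharper forms of Lemmas~\ref{lem:scale} and~\ref{lem:key}.

\end{document}
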